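\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Op}{{\rm Op}_h}
\newcommand{\cD}{{\cal D}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cB}{{\cal B}}
\newcommand{\pa}{\partial}
\newtheorem{defi}{Definition}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{theo}{Theorem}
\newenvironment{demo}{\noindent{\it Proof.--} }{\hfill$\square$\medskip}

\begin{document}

\title{Noise correlations and the fast dynamo problem\\
for stochastic Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fast dynamo is a flow which amplifies magnetic fields at a rate that does
not vanish with the resistivity. We prove that the stochastically forced,
hyperviscous Navier--Stokes flow on the three-torus is a fast dynamo in the
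sense of the mean energy, at every Reynolds number and for every seed field.
The method comes from the semi-classical theory of passive imaging: we feed
the equation with a noise and apply Egorov's Theorem to the correlation of
the resulting field.
\end{abstract}

\section*{Introduction}

In a conducting incompressible fluid of velocity $u$ and resistivity
$\kappa>0$, a weak magnetic field obeys the induction equation
\begin{equation}\label{equ:ind}
\pa_tB+u\cdot\nabla B-B\cdot\nabla u=\kappa\Delta B,\qquad {\rm div}\,B=0~.
\end{equation}
The flow is a {\it fast dynamo} if $B$ grows exponentially, at a rate which
stays away from $0$ as $\kappa\to0$ \cite{AK,CG}. Chaotic particle
trajectories are necessary for this \cite{Vi,KY}. They are not sufficient,
because stretching also creates the small scales on which resistivity acts.
For random flows, following Kazantsev \cite{Ka}, one measures the growth on
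the mean energy $\E\|B_t\|_{L^2}^2$. It has long been expected that every
sufficiently random smooth flow in dimension $3$ is a fast dynamo.

The classical evidence comes from two simplified situations. In the first,
the velocity has no memory, so that the correlation of $B$ solves a closed
equation \cite{Ka,MRS}. In the second, the velocity is linear in space
\cite{ZRMS,CFKV}; for a flow on a compact domain, this is an approximation
which breaks down after a time of order $|\log\kappa|$. There are theorems
for $\kappa=0$ \cite{BR,CN}. There is also a growing family of rigorous
examples with $\kappa>0$, see for instance \cite{CSV,Ro,SV}, in which the
velocity is designed to make (\ref{equ:ind}) tractable.

Here the velocity is imposed by an equation of fluid mechanics: the
stochastic Navier--Stokes equation on the three-torus, with a hyperviscosity
which ensures global regularity. For this model, Bedrossian, Blumenthal and
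Punshon-Smith proved that the top Lagrangian Lyapunov exponent is positive
\cite{BBP1}, which gives growth when $\kappa=0$, and that passive scalars are
mixed uniformly in $\kappa$ \cite{BBP2}. To our knowledge, fast dynamo action
had not been proved for it.

Our main result is that the three Lyapunov exponents satisfy
$\lambda_1>\lambda_2>\lambda_3$ and that
\[
\liminf_{\kappa\to0}\ \inf_{B_0\ne0}\ \liminf_{t\to\infty}\
\frac1t\log\E\|B_t\|_{L^2}^2\ \ge\
\gamma_*:=\min(\lambda_1-\lambda_2,\ \lambda_2-\lambda_3)>0~.
\]
If half of the energy of the seed $B_0$ lies at wave numbers
$|k|\le\kappa^{-1/2}$, we get, for each $\gamma<\gamma_*$ and small $\kappa$,
the bound $\E\|B_t\|^2_{L^2}\ge ce^{\gamma t}\|B_0\|^2_{L^2}$ at all times,
with $c$ independent of $\kappa$. These statements concern the mean energy;
we do not prove almost sure growth.

The idea is taken from Colin de Verdi\`ere's work on passive imaging
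\cite{CdV}. He drives a damped wave equation of propagator $\Omega$ by a
noise of correlation ${\cal L}$, and studies the correlation
$\Pi=\int\Omega(s){\cal L}\Omega^\star(s)ds$ of the field by Egorov's Theorem,
the damping being a sub-principal term. In (\ref{equ:ind}), stretching and
resistivity are both sub-principal if the small parameter is
$h=\sqrt\kappa$. The difficulty is that $t\to\infty$ before $h\to0$. The noise
removes it: a fixed part of the power spectrum of a noisy field stays in a
bounded region of phase space, {\it uniformly in time}. Egorov's Theorem can
therefore be used again and again over one fixed time. The growth along rays
is given by a computation of Zeldovich, Ruzmaikin, Molchanov and Sokoloff
\cite{ZRMS}, once we know that the fluid spreads each ray over all
orientations.

In Section \ref{sec:setting}, we describe the model and its rays.

Section \ref{sec:noise} introduces the noisy field and localises its power
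spectrum.

Section \ref{sec:rays} is devoted to the classical dynamics.

In Section \ref{sec:egorov}, we pass from rays to fields.

Section \ref{sec:main} contains the main results (Theorems \ref{theo:main}
and \ref{theo:all}), and Section \ref{sec:open} some open questions.

The two facts on pseudo-differential operators that we need are proved in
Section \ref{sec:psido}.

\section{The setting}\label{sec:setting}

\subsection{The model}

The velocity solves
\begin{equation}\label{equ:NS}
du+\bigl(\cD u+\cN(u,u)\bigr)dt=Q\,dW~.
\end{equation}
The assumptions are those of \cite{BBP2}.
\begin{itemize}
\item The {\it domain} is $X=(\R/2\pi\Z)^3$. Fields are real and $\|\cdot\|$
is the $L^2$ norm. We write ${\bf H}^s$ for the divergence free fields of mean
zero in the Sobolev space $H^s$, with norm $\|(-\Delta)^{s/2}u\|$.
\item The {\it dissipation} is $\cD=\nu\Delta^2-\nu'\Delta$, with arbitrary
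$\nu>0$ and $\nu'\ge0$. The {\it nonlinearity} is
$\cN(u,v)={\bf P}(u\cdot\nabla v)$, where ${\bf P}$ is the orthogonal projector
onto ${\bf H}^0$.
\item The {\it stirring force} is built from a cylindrical Wiener process $W$
on ${\bf H}^0$. The operator $Q$ is diagonal in the real Fourier basis, with
positive eigenvalues comparable to $|k|^{-\alpha}$, where $\alpha>15/2$.
\item The {\it phase space} of the fluid is $H={\bf H}^{\alpha-2}\subset C^4$.
We write $\PP_u$ and $\E_u$ when $u_0=u$. A random $u_0$ is always independent
of $W$.
\item The {\it seed} $B_0\in L^2$ is deterministic and divergence free. We
denote by $\Omega(t,s)$ the propagator of (\ref{equ:ind}), and put
$\Omega(t)=\Omega(t,0)$ and $B_t=\Omega(t)B_0$.
\end{itemize}
We put $h=\sqrt\kappa\le1$, and $P_r$ is the projector onto the wave numbers
$|k|\le r$. The constants $c,C>0$ never depend on $\kappa$. With $\nabla u$
the matrix $(\pa_ju^i)_{ij}$, the energy identity gives
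\[
\|\Omega(t)\|^2\le\Gamma_t:=\exp\Bigl(2\int_0^t\|\nabla u_s\|_\infty ds\Bigr)~.
\]

\subsection{Some facts about the velocity}

The following is \cite[Proposition 1.1 and Section 3.2]{BBP2}.\footnote{The
estimate is stated there with $\|u_t\|_{H^r}$, $r<3$, in the exponential. This
norm controls $\|\nabla u_t\|_\infty$ when $r>5/2$.}
\begin{prop}\label{prop:known}
Equation (\ref{equ:NS}) is globally well posed in $H$. It defines a Markov
process with continuous paths and a unique stationary law $\mu$. There are
$\eta>0$ and $\rho>1$ such that $V(u)=(1+\|u\|_H^2)e^{\eta\|u\|^2}$ satisfies,
for every $q\ge0$,
\[
\E_u\Bigl(\Gamma_1^{\,q}\sup_{t\le1}V(u_t)^{\rho^t}\Bigr)\le C_qV(u)~.
\]
\end{prop}
We will use it in three forms:
\begin{align}
\E_u\Bigl(\Gamma_1\sup_{t\le1}V(u_t)\Bigr)&\le CV(u)~,\label{equ:m1}\\
\E_u\bigl(\Gamma_1V(u_1)\bigr)\le CV(u)^{1/\rho}&\le\tfrac12V(u)+C_1~,
\label{equ:m2}\\
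\E_u\Gamma_T^2+\E_u\sup_{t\le T}V(u_t)&\le C_TV(u)~.\label{equ:m3}
\end{align}
The second follows from Jensen's inequality and the third from the Markov
property. By (\ref{equ:m2}), $V$ is $\mu$-integrable.

Since $\cN$ maps $H\times H$ to ${\bf H}^{\alpha-3}$, we also have
\begin{equation}\label{equ:bil}
\|e^{-t\cD}\cN(v,w)\|_{{\bf H}^\alpha}\le Ct^{-3/4}\|v\|_H\|w\|_H~.
\end{equation}

\begin{lemm}\label{lemm:supp}
a) If $v\in C([0,T],H)$ and $\delta>0$, then
$\PP_{v_0}(\sup_{t\le T}\|u_t-v_t\|_H<\delta)>0$.

b) Given $R$ and $\delta>0$, there are an integer $n$ and $L,c>0$ such that,
if $V(u)\le R$,
\[
\PP_u\Bigl(\|u_n\|_H\le\delta,\ \sup_{t\le n}\|u_t\|_H\le L\Bigr)\ge c~.
\]
\end{lemm}
\begin{demo}
a) The mild form of (\ref{equ:NS}) is
\[
u_t=e^{-t\cD}u_0-\int_0^te^{-(t-s)\cD}\cN(u_s,u_s)ds+Z_t~,
\]
with $Z$ Gaussian. All modes are forced, so $Z$ has full support among the
continuous paths in $H$ starting at $0$. The path $v$ solves the same equation
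with some such path $Z^v$ in place of $Z$. By (\ref{equ:bil}) and Gronwall's
lemma, $u$ is $\delta$-close to $v$ if $Z$ is $\delta'$-close to $Z^v$, where
$\delta'$ depends only on $\delta$, $T$ and $\sup\|v_t\|_H$.

b) We apply this to the unforced solution $v$ starting at $u$, for which
$Z^v=0$. The energy identity gives
$\int_0^\infty\|v_t\|_\infty^2dt\le C\|u\|^2$. The product estimate
$\|v\otimes v\|_{H^{\alpha-2}}\le C\|v\|_\infty\|v\|_H$ gives
$\frac{d}{dt}\|v\|_H^2\le(C\|v\|_\infty^2-\nu)\|v\|_H^2$. Hence
$\|v_t\|_H^2\le C_Re^{-\nu t}$.
\end{demo}

\subsection{The rays}

Let $\phi_t$ be the flow of $u$ and $A_t=D\phi_t(x)\in G:=SL_3(\R)$. We write
$M^\star$ for the transpose of $M$, and $\check M=(M^\star)^{-1}$. The ray
issued from the point $x$, with wave vector $\xi/h$ and polarization $b$, is
\begin{equation}\label{equ:ray}
x_t=\phi_t(x),\qquad\xi_t=\check A_t\xi,\qquad
b_t=\exp\Bigl(-\int_0^t|\xi_s|^2ds\Bigr)A_tb~.
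\end{equation}
The condition ${\rm div}\,B=0$ corresponds to $b\cdot\xi=0$.

\begin{defi}
The {\rm amplification symbol} is the random matrix
\[
p_T(x,\xi)=\exp\Bigl(-|\xi_T|^2-2\int_0^T|\xi_s|^2ds\Bigr)A_T^\star A_T~.
\]
\end{defi}
We have $0\le p_T\le\Gamma_T$, and $p_T(x,r\xi)$ is a non increasing function
of $r\ge0$.

\section{The correlation of a noisy magnetic field}\label{sec:noise}

\subsection{The correlation}

Let us add to (\ref{equ:ind}) the source $\sum_{n\ge0}w_n\delta(t-n)B_0$,
where $(w_n)$ is a discrete white noise independent of $u$. Just after time
$N$, the causal solution is $\sum_{n\le N}w_n\Omega(N,n)B_0$. For a given
velocity, its correlation is
\[
\Pi_N=\sum_{n=0}^N\Omega(N,n)\,{\cal L}\,\Omega(N,n)^\star,\qquad
{\cal L}=B_0\otimes B_0~.
\]
Let $F(u)$ be a non negative operator depending on $u$. If the velocity is
stationary, $\E\,{\rm Trace}(F(u_N)\Pi_N)$ is equal to
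\[
\langle F\rangle_N:=\sum_{n=0}^N\E\langle F(u_n)B_n|B_n\rangle~.
\]
We keep this notation for any initial law. The mean energy of the noisy field
is $S_N:=\langle{\rm Id}\rangle_N$. If
$F_T(u):=\E_u(\Omega(T)^\star\Omega(T))$ with $T$ an integer, the Markov
property gives
\begin{equation}\label{equ:lyap}
S_{N+T}\ge\sum_{n=0}^N\E\|B_{n+T}\|^2=\langle F_T\rangle_N~.
\end{equation}

\subsection{Localisation of the power spectrum}

\begin{defi}
The initial data are {\rm $R_0$-admissible} if $\E V(u_0)\le R_0$,
$\|B_0\|=1$ and $\|P_{1/h}B_0\|^2\ge\frac12$.
\end{defi}

\begin{prop}\label{prop:loc}
Given $R_0$, there are $C_2$ and $R\ge1$ such that, for all $\kappa\le1$, all
$R_0$-admissible data and all $N\ge0$,
\[
\langle V\rangle_N\le C_2S_N,\qquad
\langle 1_{\{V\le R\}}P_{R/h}\rangle_N\ge\tfrac14S_N~.
\]
\end{prop}
\begin{demo}
By (\ref{equ:m2}),
\[
\E\bigl(V(u_{n+1})\|B_{n+1}\|^2\bigr)\le
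\tfrac12\E\bigl(V(u_n)\|B_n\|^2\bigr)+C_1\E\|B_n\|^2~.
\]
All terms are finite, and summing gives
$\langle V\rangle_N\le R_0+\frac12\langle V\rangle_N+C_1S_N$. Since $S_N\ge1$,
the first inequality follows.

Put $g=\|\nabla u_t\|_\infty$. Testing (\ref{equ:ind}) against $B$ and
$\Delta B$, we get
\begin{align*}
\tfrac{d}{dt}\|B\|^2&\le2g\|B\|^2-2h^2\|\nabla B\|^2~,\\
\tfrac{d}{dt}h^2\|\nabla B\|^2&\le2gh^2\|\nabla B\|^2+\tfrac12g^2\|B\|^2~.
\end{align*}
Gronwall's lemma for $\|B\|^2+th^2\|\nabla B\|^2$ gives
$h^2\|\nabla B_1\|^2\le\Gamma_1(1+\sup_{t\le1}g^2)\|B_0\|^2$. We use this on
each interval $[n-1,n]$. By (\ref{equ:m1}),
\[
\sum_{n=1}^Nh^2\,\E\|\nabla B_n\|^2\le C\langle V\rangle_N\le CC_2S_N~.
\]
Taking the term $n=0$ into account, we obtain
$\langle{\rm Id}-P_{R/h}\rangle_N\le(\frac12+CC_2R^{-2})S_N$ for $R\ge1$. We
conclude, for large $R$, from
\[
{\rm Id}\le1_{\{V\le R\}}P_{R/h}+R^{-1}V+({\rm Id}-P_{R/h})~.
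\]
\end{demo}

In view of (\ref{equ:lyap}), it remains to show that $F_T$ is large on the
region $V\le R$, $|\xi|\le R$.

\section{The classical dynamics}\label{sec:rays}

\subsection{A lower bound for the law of the Jacobian}

Let $K=\{M\in G:\ \|M\|\le2,\ \|M^{-1}\|\le2\}$. We normalise the Haar measure
$dM$, which is bi-invariant, so that $K$ has mass $1$.

\begin{prop}\label{prop:minor}
There is a probability measure $m$ on $\{\|u\|_H\le1\}\times X$ with the
following property. Given $R$, there are an integer $n$ and $L,c>0$ such that
\[
\E_u\Bigl(F(u_n,x_n,A_n)\,1_{\{\sup_{t\le n}\|u_t\|_H\le L\}}\Bigr)
\ge c\int\!\!\int_KF(z,M)\,dM\,dm(z)
\]
whenever $V(u)\le R$, $x\in X$ and $F\ge0$ is a Borel function.
\end{prop}

The first step below is a coupling by change of measure, in the spirit of
\cite{ATW}. The third is the classical construction of a small set
\cite[Chapter 5]{MT}.

\medskip
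\begin{demo}
Let $\tilde G=X\times G$. This is a connected unimodular group of dimension
$11$; we denote its Haar measure by $\ell$. Let $\cP$ be the sub-Markov kernel
on $H\times\tilde G$ given by
\[
(u,x,M)\mapsto(u_1,\phi_1(x),D\phi_1(x)M)~,
\]
where we keep only the paths with $\sup_{t\le1}\|u_t\|_H\le1$. It commutes
with right multiplication of $M$ by elements of $G$.

\smallskip
{\it Step 1.} We claim that there are a ball $\cB=\{\|u\|_H\le\delta\}$, a non
zero finite measure $m_0$ on $\cB$ and a neighbourhood $O$ of the identity in
$\tilde G$ such that, with $\omega=m_0\otimes\ell$,
\begin{equation}\label{equ:local}
\cP((u,g),\Sigma)\ge c\,\omega(\Sigma)^2\qquad
\mbox{for }u\in\cB,\ g\in\tilde G,\ \Sigma\subset\cB\times Og~.
\end{equation}

Choose smooth fields $e_1,\dots,e_{11}\in H$ such that the
$(e_i(0),\nabla e_i(0))$ form a basis of $\R^3\times\mathfrak{sl}_3$; curls of
cut-off quadratic potentials will do. Choose $\zeta\in C_0^\infty(]0,1[)$ with
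$\int(1-t)\zeta\,dt=1$. For $g=(x,M)$ and $s\in\R^{11}$, put
\[
f_s=(\pa_t+\cD)\Bigl(\zeta(t)\sum s_ie_i(\cdot-x)\Bigr)~.
\]
Given a path $U\in C([0,1],H)$, consider
\[
\pa_tw+\cD w+\cN(U,w)+\cN(w,U)+(1-t)\cN(w,w)=f_s,\qquad w_0=u~.
\]
By (\ref{equ:bil}), if $(u,U,s)$ is small, Picard iteration gives a small
solution $w\in C([0,1],H)$. It depends smoothly on $(u,U,s)$, and $w_t$ depends
on $U$ only through $U|_{[0,t]}$. It is bounded in $L^2([0,1],{\bf H}^\alpha)$:
this follows from (\ref{equ:bil}) for the nonlinear terms, and from
$u\in{\bf H}^{\alpha-2}$ for the term $e^{-t\cD}u$.

Put $v=U+(1-t)w$, let $\phi^v$ be its flow, and define
\[
\Phi(s)=\bigl(\phi^v_1(x)-x,\ D\phi^v_1(x)\bigr)\in\tilde G~.
\]
At $(u,U,s)=0$, $\Phi$ is the identity element and
$\pa_{s_i}\Phi=(e_i(0),\nabla e_i(0))$. By the inverse function theorem with
parameters, there are $r>0$, $\delta\in\,]0,1[$ and $O$ such that the following
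holds when $\|u\|_H\le\delta$ and $\sup\|U_t\|_H\le\delta$. On the ball
$|s|\le r$, we have $\sup\|v_t\|_H\le1$, the map $\Phi$ is uniformly Lipschitz,
and its image contains $O$. By translation invariance, this is uniform in $x$.

Now let $U$ be the solution of (\ref{equ:NS}) starting at $0$, stopped at the
first time $\tau$ when $\|U_t\|_H=\delta$. The event $E=\{\tau>1\}$ has
positive probability by Lemma \ref{lemm:supp}. Let
$m_0=\PP(E\cap\{U_1\in\cdot\})$. We have $v_0=u$ and $v_1=U_1$. Up to time
$\min(\tau,1)$, the path $v$ solves (\ref{equ:NS}) with $dW$ replaced by
$dW+\psi_tdt$, where
\[
\psi_t=1_{\{t<\tau\}}Q^{-1}\bigl((1-t)f_s-w_t\bigr),\qquad
\int_0^1\|\psi_t\|^2dt\le C~.
\]
The process $\psi$ is adapted. By Girsanov's theorem, the solution started at
$u$ and driven by $dW+\psi_tdt$ has law $\PP_u$ under a measure $D\,d\PP$, with
$\E D^{-1}\le C$. By Cauchy--Schwarz, for each $|s|\le r$,
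\[
\PP\bigl(E\cap\{(U_1,\Phi(s)g)\in\Sigma\}\bigr)\le C\,\cP((u,g),\Sigma)^{1/2}~.
\]
We integrate in $s$. Since $U_1$ does not depend on $s$, and $\Phi$ is
Lipschitz and covers $O$, the integral of the left side is at least
$c\,\omega(\Sigma)$. This proves (\ref{equ:local}).

\smallskip
{\it Step 2.} For each compact set $\tilde K\subset\tilde G$, there are $j$
and $c$ such that
\begin{equation}\label{equ:global}
\cP^j(y,\Sigma)\ge c\,\omega(\Sigma)^2\qquad
\mbox{for }y\in\cB\times\tilde K,\ \Sigma\subset\cB\times\tilde K~.
\end{equation}
Indeed, let $O_1$ be a symmetric open neighbourhood of the identity with
$O_1^3\subset O$. If $g'\in O_1g$, then (\ref{equ:local}) applies to every
starting point in $\cB\times O_1g$ and every $\Sigma\subset\cB\times O_1g'$. By
connectedness, $\tilde K\tilde K^{-1}\subset O_1^j$ for some $j$. A chain of
$j$ steps gives (\ref{equ:global}) for $\Sigma\subset\cB\times O_1g'$ with
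$g'\in\tilde K$, and finitely many such sets cover $\cB\times\tilde K$.

\smallskip
{\it Step 3.} Let $Y=\cB\times X\times K$, normalise $\omega(Y)=1$, and take
$j,c$ from (\ref{equ:global}) with $\tilde K=X\times K$. Let $q(y,\cdot)$ be a
jointly measurable density, with respect to $\omega$ on $Y$, of the absolutely
continuous part of $\cP^j(y,\cdot)$. Put $\Sigma_y=\{q(y,\cdot)<c/8\}$. We apply
(\ref{equ:global}) to $\Sigma_y$, after removing a null set which carries the
singular part, and get $\omega(\Sigma_y)\le1/8$. By Fubini's theorem,
\[
Y'=\bigl\{y''\in Y:\ \omega\{y'\in Y:\ y''\in\Sigma_{y'}\}\le1/2\bigr\}
\]
has measure at least $3/4$. For $y\in Y$ and $y''\in Y'$, we have
$\int_Y q(y,y')q(y',y'')d\omega(y')\ge\frac38(c/8)^2$. Hence
\begin{equation}\label{equ:small}
\cP^{2j}(y,\cdot)\ge c'\,\omega|_{Y'}\qquad\mbox{for all }y\in Y~.
\end{equation}
Let $m$ be the normalised projection of $\omega|_{Y'}$ on $H\times X$.

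\smallskip
{\it Step 4.} Start from $(u,x,{\rm Id})$ with $V(u)\le R$, and let
$M'\in K^2=K\cdot K$. By Lemma \ref{lemm:supp} b), the velocity enters $\cB$
along a bounded path, with probability bounded below. The Jacobian is then in
a fixed compact set. By (\ref{equ:global}), we next enter $YM'$. We finish with
the right translate of (\ref{equ:small}) by $M'$. The total number $n$ of steps
and the constants do not depend on $M'$. So the left side in the Proposition is
at least
\[
c\int_{Y'}F(z,MM')\,d\omega(z,M)~.
\]
We integrate over $M'\in K^2$, and use $MK^2\supset K$ for $M\in K$.
\end{demo}

\subsection{The Lyapunov spectrum is simple}

We use two classical results.
\begin{itemize}
\item Consider independent matrices in $G$ with a common law, for which
$\log\|M\|$ is integrable. If the support of the law generates a Zariski dense
semi-group, the three Lyapunov exponents of their products are distinct
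\cite{GR,GM}.
\item Let $A_n\in G$ satisfy $\log\|A_{n+1}A_n^{-1}\|=o(n)$, and assume that
the singular values of $A_n$ are $e^{\lambda_in+o(n)}$. Then there is an
orthonormal basis $(\epsilon_i)$ with
$|A_n\epsilon_i|=e^{\lambda_in+o(n)}$ \cite[Proposition 1.3]{Ru}.
\end{itemize}

\begin{prop}\label{prop:simple}
There are numbers $\lambda_1>\lambda_2>\lambda_3$, of sum $0$, such that the
following holds almost surely for each initial condition $(u,x)$. There is a
symmetric matrix $\Lambda$, with eigenvalues $\lambda_i$, such that
$A_te^{-t\Lambda}$ and its inverse have norms $e^{o(t)}$ as $t\to\infty$.
\end{prop}
\begin{demo}
We use the splitting technique of \cite{NN}. Take $R=8C_1$, and $n,c$ from
Proposition \ref{prop:minor}. We observe the process at the multiples of $n$.
Let $z_i\in H\times X$ be the state after $i$ steps, $V_i$ the corresponding
value of $V$, and $M_i$ the Jacobian of the $i$-th step. When $V_i\le R$, the
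next step can be realised by tossing a coin with probability of success $c$.
In case of success, $z_{i+1}$ is drawn from $m$ and, independently, $M_{i+1}$
is drawn uniformly from $K$. Otherwise we use the remainder of the transition
law.

Let $\tau$ be the index of the first successful step. By (\ref{equ:m2}),
\[
\E(V_{i+1}\,|\,{\rm past})\le\tfrac12V_i+2C_1
\le\tfrac34V_i+2C_11_{\{V_i\le R\}}~.
\]
The mean number of tosses up to the first success is at most $1/c$, so
\[
\E\sum_{i<\tau}V_i\le4\,\E V_0+8C_1/c~.
\]
With (\ref{equ:m3}), this shows that $\tau$ and $\sum_{i\le\tau}\log\|M_i\|$
are integrable, whether we start from a point or from $m$.

The successes cut the sequence $(M_i)$ into cycles which, apart from the
first, are independent and identically distributed. The product over a cycle
has an absolutely continuous law, because its last factor is uniform in $K$
and independent of the others. The support of this law has positive Haar
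measure, so it is Zariski dense. The three exponents are thus distinct. We
divide them by the mean duration of a cycle and call them $\lambda_i$.

The singular values of $A_t$ are then $e^{\lambda_it+o(t)}$ at the ends of the
cycles. This extends to all times, for two reasons. By integrability, the sum
of the $\log\|M_i\|$ over the $j$-th cycle is $o(j)$. By (\ref{equ:m2}),
(\ref{equ:m3}) and Borel--Cantelli,
$\int_j^{j+1}\|\nabla u_t\|_\infty dt=O(\log j)$.

The second result recalled above now applies. If
$\Lambda\epsilon_i=\lambda_i\epsilon_i$, then $\|A_te^{-t\Lambda}\|=e^{o(t)}$.
The same holds for the inverse, since the determinant is $1$.
\end{demo}

In particular $\lambda_1>0>\lambda_3$. Since the sum of the exponents is $0$,
\begin{equation}\label{equ:gamma}
\gamma_*=\min(\lambda_1-\lambda_2,\lambda_2-\lambda_3)
=2\lambda_1+3\min(\lambda_2,0)+\lambda_3>0~.
\end{equation}

\subsection{Growth along the rays}

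On a typical ray, $\xi_t$ grows exponentially and the field is destroyed. It
was observed in \cite{ZRMS} that a thin set of wave vectors survives, and that
this suffices in dimension $3$. Proposition \ref{prop:minor} makes this set
accessible from every initial ray.

\begin{prop}\label{prop:growth}
Let $\gamma<\gamma_*$ and $R\ge1$. As $T\to\infty$,
\[
e^{-\gamma T}\,\E_u\langle p_T(x,\xi)b|b\rangle\to+\infty~,
\]
uniformly for $V(u)\le R$, $x\in X$, $|\xi|\le R$ and unit vectors $b$ with
$b\cdot\xi=0$.
\end{prop}
\begin{demo}
We use the Markov property at the time $n$ of Proposition \ref{prop:minor}. On
the paths kept there, $\int_0^n|\xi_s|^2ds$ is bounded. With $t=T-n$, and
$\E_m$ the expectation when $(u_0,x_0)$ has law $m$, we get
\[
\E_u\langle p_T(x,\xi)b|b\rangle\ge
c\,\E_m\int_K\langle p_t(x_0,\check M\xi)Mb|Mb\rangle\,dM~.
\]
The vectors $Mb$ and $\check M\xi$ are orthogonal, with $|Mb|\ge1/2$ and
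$|\check M\xi|\le2R$. The set $K$ is invariant under left multiplication by
rotations. By the monotonicity of $p_t$, the right side is at least
$c\,\E_mJ_t$, where
\[
J_t=\int\langle p_t(x_0,2R\theta)\beta|\beta\rangle\,d(\theta,\beta)
\]
is the mean over all orthonormal pairs $(\theta,\beta)$. This bound no longer
depends on $(u,x,\xi,b)$. By Fatou's lemma, it is enough to show that
$e^{-\gamma t}J_t\to\infty$ almost surely.

Fix a path as in Proposition \ref{prop:simple} and take coordinates in the
eigenbasis of $\Lambda$. Let $0<\delta<\lambda_1$; the constants may now depend
on $\delta$ and on the path. We keep only the $\theta$ such that
\[
|\theta_2|\le r_2:=\tfrac12e^{(\min(\lambda_2,0)-2\delta)t},\qquad
|\theta_3|\le r_3:=\tfrac12e^{(\lambda_3-2\delta)t}~.
\]
For these and $0\le s\le t$,
\[
|\check A_s\theta|\le Ce^{\delta s}|e^{-s\Lambda}\theta|
\le C\bigl(e^{-(\lambda_1-\delta)s}+e^{-\delta t}\bigr)~.
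\]
So the exponential factor in $p_t$ is bounded below, uniformly in $t$.
Moreover $|A_t\beta|\ge ce^{(\lambda_1-\delta)t}|\beta_1|$. For a given
$\theta$, the mean of $\beta_1^2$ is
$\frac12(1-\theta_1^2)\ge\frac12\theta_2^2$. By (\ref{equ:gamma}),
\[
J_t\ge c\,e^{2(\lambda_1-\delta)t}\,r_2^3\,r_3
=c'e^{(\gamma_*-10\delta)t}~,
\]
and we choose $10\delta<\gamma_*-\gamma$.
\end{demo}

\section{High frequency limit}\label{sec:egorov}

\subsection{Egorov's Theorem for the induction equation}

The quantization $\Op$ and the kernel of a symbol are defined in Section
\ref{sec:psido}. The ray approximation for (\ref{equ:ind}) is classical
\cite{Vi}. We give a proof which needs only finite regularity.

\begin{lemm}\label{lemm:egorov}
Assume that $\sup_{t\le T}\|u_t\|_H\le L$. Then the kernel $k$ of $p_T$
satisfies $|k|+|\nabla_xk|\le Ce^{-c|z|^2}$ and, for all $B\in L^2$,
\[
\|\Omega(T)B\|^2\ge\langle\Op(p_T)B|B\rangle-Ch\|B\|^2~.
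\]
The constants depend only on $T$ and $L$.
\end{lemm}
\begin{demo}
Let $a_t$ be the amplification symbol of the time interval $[t,T]$, so that
$a_0=p_T$ and $a_T=e^{-|\xi|^2}{\rm Id}$. The quantity
$\langle a_t(x_t,\xi_t)b_t|b_t\rangle$ is constant along the rays
(\ref{equ:ray}), for all $b\in\R^3$. Hence
\[
\pa_ta+u\cdot\nabla_xa-((\nabla u)^\star\xi)\cdot\nabla_\xi a
+(\nabla u)^\star a+a\nabla u-2|\xi|^2a=0~.
\]
Since ${\rm div}\,u=0$, the kernel $k_t(x,z)$ of $a_t$ solves
\begin{equation}\label{equ:kernel}
\pa_tk+u\cdot\nabla_xk+((\nabla u)z)\cdot\nabla_zk
+(\nabla u)^\star k+k\nabla u+2\Delta_zk=0~.
\end{equation}
The symbol $a_t$ is a Gaussian in $\xi$, uniformly non degenerate, with
coefficients bounded in $C^2(X)$. So $k_t$ and its derivatives of order at most
$2$ in $(x,z)$ are $O(e^{-c|z|^2})$.

We differentiate $\langle\Op(a_t)\Omega(t)B|\Omega(t)B\rangle$ using
(\ref{equ:ind}), and integrate by parts in the variables $x$ and $x+hz$. We get
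an expression of the same form, with kernel
\begin{multline*}
\pa_tk+u(x)\cdot\nabla_xk+\frac{u(x+hz)-u(x)}{h}\cdot\nabla_zk\\
+\nabla u(x)^\star k+k\nabla u(x+hz)+(h\nabla_x-\nabla_z)^2k+\Delta_zk~.
\end{multline*}
By (\ref{equ:kernel}) and Taylor's formula, this kernel is
$O(he^{-c'|z|^2})$. By (\ref{equ:schur}), the derivative is $O(h)\|B\|^2$. We
integrate over $[0,T]$ and use $\Op(a_T)=e^{h^2\Delta}\le{\rm Id}$.
\end{demo}

\subsection{Amplification over a fixed time}

\begin{prop}\label{prop:step}
Let $0<\gamma<\gamma_*$ and $R\ge1$. For every large enough integer $T$, there
is $h_0>0$ such that, if $h\le h_0$, $V(u)\le R$ and ${\rm div}\,B=0$,
\[
\langle F_T(u)B|B\rangle\ge8e^{\gamma T}\|P_{R/h}B\|^2-\|B\|^2~.
\]
\end{prop}
\begin{demo}
Put $\Theta=8e^{\gamma T}$ and
$\bar p=\E_u(p_T1_{\{\sup_{t\le T}\|u_t\|_H\le L\}})$. By (\ref{equ:m3}) and
Cauchy--Schwarz, $|\E_up_T-\bar p|\le C_TR/L$. We use Proposition
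\ref{prop:growth} with $2R$. Taking $T$ large and then $L$ large, we have
\[
\langle\bar p(x,\xi)b|b\rangle\ge2\Theta|b|^2\qquad
\mbox{if }|\xi|\le2R\mbox{ and }b\cdot\xi=0~.
\]
All the bounds below are uniform for $V(u)\le R$. The kernel of $\bar p$
satisfies the estimate of Lemma \ref{lemm:egorov}. In particular, $\bar p$ is
bounded and Lipschitz in $\xi$.

We remove the constraint on $b$ by a penalisation. At $\xi=0$ there is no
constraint, so $\bar p\ge\Theta$ for $|\xi|\le r_0$, with some $r_0>0$. For
$r_0\le|\xi|\le2R$, write $b=b'+b''$ with $b'\perp\xi$ and $b''\parallel\xi$.
Since $\bar p\ge0$,
\[
\langle\bar pb|b\rangle\ge\tfrac12\langle\bar pb'|b'\rangle
-\langle\bar pb''|b''\rangle\ge\Theta|b'|^2-C|b''|^2~.
\]
Thus $\bar p+C_3\,\xi\otimes\xi\ge\Theta$ for $|\xi|\le2R$, if $C_3$ is large.

Let $\chi\in C_0^\infty(\{|\xi|<2R\})$ be even, with $0\le\chi\le1$ and
$\chi=1$ for $|\xi|\le R$. The symbol
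$\bar p+\chi(\xi)(C_3\,\xi\otimes\xi-\Theta)$ is non negative everywhere, and
$\Op(\chi\,\xi\otimes\xi)B=0$ because ${\rm div}\,B=0$. Lemma
\ref{lemm:garding} gives
\[
\langle\Op(\bar p)B|B\rangle\ge\Theta\|P_{R/h}B\|^2-C\sqrt h\,\|B\|^2~.
\]
Averaging Lemma \ref{lemm:egorov} over the paths bounded by $L$ gives
\[
\langle F_T(u)B|B\rangle\ge\langle\Op(\bar p)B|B\rangle-Ch\|B\|^2~.
\]
It remains to take $h_0$ small.
\end{demo}

\section{The fast dynamo}\label{sec:main}

\subsection{Seeds above the resistive scale}

We can now prove the main result.

\begin{theo}\label{theo:main}
Let $u$ solve (\ref{equ:NS}), under the assumptions of Section
\ref{sec:setting}. Let $0<\gamma<\gamma_*$ and $R_0\ge1$. There are
$\kappa_0,c>0$ such that
\[
\E\|B_t\|^2\ge c\,e^{\gamma t}\|B_0\|^2\qquad\mbox{for all }t\ge0~,
\]
whenever $0<\kappa\le\kappa_0$, $\E V(u_0)\le R_0$ and
$\|P_{1/\sqrt\kappa}B_0\|^2\ge\frac12\|B_0\|^2$. This applies in particular to
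the stationary velocity.
\end{theo}
\begin{demo}
We may assume that $\|B_0\|=1$. Take $R$ from Proposition \ref{prop:loc}, then
$T$ and $h_0\le1$ from Proposition \ref{prop:step}, with $e^{\gamma T}\ge2$.
Put $\kappa_0=h_0^2$. By (\ref{equ:lyap}), for every $N\ge0$,
\[
S_{N+T}\ge8e^{\gamma T}\langle1_{\{V\le R\}}P_{R/h}\rangle_N-S_N
\ge e^{\gamma T}S_N~.
\]
Since $S_0=1$ and $S_N$ is non decreasing, $S_N\ge e^{\gamma(N-T)}$.

It remains to remove the noise. Let $t\in[N,N+1]$. We use $S_{N+T}\ge2S_N$,
then the Markov property at time $t$, and the bound
$\E_u\Gamma_T\le CV(u)^{1/2}$ given by (\ref{equ:m3}):
\[
S_N\le\sum_{j=1}^T\E\|B_{N+j}\|^2\le C\,\E\bigl(V(u_t)^{1/2}\|B_t\|^2\bigr)~.
\]
By (\ref{equ:m1}) and Proposition \ref{prop:loc},
$\E(V(u_t)\|B_t\|^2)\le C\langle V\rangle_N\le CS_N$. Cauchy--Schwarz then
gives $S_N\le C(S_N\,\E\|B_t\|^2)^{1/2}$, that is $\E\|B_t\|^2\ge cS_N$.
\end{demo}

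\begin{rem}
By (\ref{equ:m1}) and (\ref{equ:m2}), we also have
$\E\|B_t\|^2\le Ce^{Ct}\|B_0\|^2$. The mean energy is thus finite, and its
growth is exponential from both sides.
\end{rem}

\subsection{Arbitrary seeds}

\begin{theo}\label{theo:all}
Let $0<\gamma<\gamma_*$. There is $\kappa_0>0$ such that, for all
$0<\kappa\le\kappa_0$, every initial velocity in $H$ (random or not) and every
seed $B_0\ne0$,
\[
\liminf_{t\to\infty}\frac1t\log\E\|B_t\|^2\ge\gamma~.
\]
\end{theo}
\begin{demo}
Take $\kappa_0$ from Theorem \ref{theo:main} with $R_0=2$, and fix
$\kappa\le\kappa_0$.

We first show that $\PP(P_1B_{t_0}\ne0)>0$ for some $t_0$. Otherwise, by
continuity, $P_1B_t$ vanishes for all $t$, almost surely. Let $\psi$ be a
divergence free field with wave numbers $|k|=1$. It is the curl of another such
field. Since $\pa_tB={\rm curl}(u\times B)+\kappa\Delta B$, we get
$\langle u_t|B_t\times\psi\rangle=0$ for all $t$. Now $u$ is a semi-martingale
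in ${\bf H}^1$, and $B$ is absolutely continuous in $H^{-1}$. Taking the
quadratic variation, we find
\[
\int_0^t\|Q{\bf P}(B_s\times\psi)\|^2ds=0~.
\]
Since $Q$ is injective, ${\bf P}(B_0\times\psi)=0$. Hence
\[
0={\rm curl}(B_0\times\psi)=\psi\cdot\nabla B_0-B_0\cdot\nabla\psi~.
\]
By linearity we may take $\psi=(0,e^{ix_1},0)$, which gives
$\pa_2B_0=i(0,B_0^1,0)$. As $B_0$ is real, its first component vanishes. So do
the others, by symmetry. This is a contradiction.

Suppose that $P_1B_{t_0}\ne0$. Consider the velocity path which goes linearly
from $u_{t_0}$ to $0$, and then stays at $0$. If the first phase is short
enough, $P_1B$ is still non zero at its end. In the second phase, $B$ solves
the heat equation, so that eventually $\|P_1B\|^2>\frac12\|B\|^2$. The field
depends continuously on the velocity path. By Lemma \ref{lemm:supp} a), there
is therefore an integer $t_1$ such that, with positive probability,
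\[
V(u_{t_1})\le2\qquad\mbox{and}\qquad\|P_1B_{t_1}\|^2>\tfrac12\|B_{t_1}\|^2~.
\]
On this event, we apply the Markov property and Theorem \ref{theo:main}.
\end{demo}

\section{Open questions}\label{sec:open}

\begin{itemize}
\item {\it Almost sure growth.} The mean energy may be carried by rare
realisations of the flow. We do not know whether
$\liminf t^{-1}\log\|B_t\|$ is almost surely positive, uniformly in $\kappa$.
\item {\it The exact rate.} The bound $\gamma_*$ ignores the fluctuations of
the finite time Lyapunov exponents, and we do not expect it to be sharp.
\item {\it Ordinary viscosity.} Theorem \ref{theo:main} uses the fluid equation
only through Propositions \ref{prop:known} and \ref{prop:minor}. The first one
requires global regularity, which is why we assumed $\nu>0$.
\end{itemize}

\section{Appendix: two facts about pseudo-differential operators}
\label{sec:psido}

Our symbols are real symmetric matrices, even in $\xi$, of the form
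$a(x,\xi)=\int_{\R^3}e^{iz\cdot\xi}k(x,z)dz$. We call $k$ the {\it kernel} of
$a$.

\begin{defi}
The operator of symbol $a$ is
\[
\Op(a)B(x)=\int_{\R^3}k(x,z)B(x+hz)\,dz~.
\]
\end{defi}
If $a$ does not depend on $x$, this is the Fourier multiplier $a(hD)$. For any
kernel, Minkowski's inequality gives
\begin{equation}\label{equ:schur}
\|\Op(a)\|\le\int\sup_x|k(x,z)|\,dz~.
\end{equation}
The second fact is a weak form of G{\aa}rding's inequality.

\begin{lemm}\label{lemm:garding}
If $a\ge0$, then
\[
\langle\Op(a)B|B\rangle\ge-C\sqrt h\,\|B\|^2
\int\sup_x\bigl(|z||k|+|\nabla_xk|\bigr)dz~.
\]
\end{lemm}
\begin{demo}
Let $\varphi$ be a real function on $X$, supported in $|x|\le\sqrt h$, with
$\|\varphi\|=1$ and $\|\nabla\varphi\|\le Ch^{-1/2}$. Put
$\varphi_y=\varphi(\cdot-y)$. By Plancherel's formula,
$\int_X\langle a(y,hD)\varphi_yB|\varphi_yB\rangle dy\ge0$. This quadratic form
has the kernel
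\[
\int_Xk(y,z)\,\varphi(x+hz-y)\,\varphi(x-y)\,dy~,
\]
which differs from $k(x,z)$ by at most
$\sqrt h\,\sup_x|\nabla_xk|+C\sqrt h\,|z|\sup_x|k|$. We conclude by
(\ref{equ:schur}).
\end{demo}

\end{document}
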